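# The leading constant for subgraph counts in planar graphs: existence, undecidability and transcendence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(n,H)$ be the maximum number of copies of a planar graph $H$ in an $n$-vertex planar graph. Its order of magnitude is known for every $H$, but its leading constant has been found only in special cases. We prove that $f(n,H)\sim c(H)n^k$ for every $H$, and that $c(H)$ can be computed to any precision. The limit exists in every proper minor-closed class. We then show that no algorithm decides whether $c(H)$ equals a given rational number, even for 3-connected $H$. Finally, up to a rational affine map, every polynomial-time computable real occurs as some $c(H)$. In particular, $c(H)$ can be transcendental.

## 1. Introduction

Graphs are finite and simple unless stated otherwise. A *copy* of $H$ is a subgraph isomorphic to $H$.

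### Previous results

The study of $f(n,H)$ began with Hakimi and Schmeichel [11] and Alon and Caro [2]. Huynh, Joret and Wood [13] proved that $f(n,H)=\Theta(n^k)$ for an explicit integer $k$. C.-H. Liu [17] extended this to all hereditary classes of bounded expansion.

The next problem is the leading constant. It is known for $C_3$ and $C_4$ [11], planar complete bipartite graphs and certain triangulations [2], $C_5$ [10], $P_4$ [9] and $P_5$ [8]. Cox and Martin [6] reduced several further cases to weighted optimization problems. This line of work led to
$$f(n,C_{2m})\sim (n/m)^m,\qquad f(n,C_{2m+1})\sim 2m(n/m)^m,\qquad f(n,P_{2m+1})\sim 4m(n/m)^{m+1}$$
for $m\ge3$. The first formula is due to Lv, Győri, He, Salia, Tompkins and Zhu [20]. The other two are due to Z. Liu and Wu [18, 19], who for odd cycles used a reduction of Heath, Martin and Wells [12].

All these constants are rational. So is the limiting edge density of every proper minor-closed class, by a theorem of Kapadia and Norin [14]. For general $H$, to our knowledge, even the existence of a leading constant was open.

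### New results

For a class $\mathcal G$, let $f_{\mathcal G}(n,H)$ be the maximum number of copies of $H$ in a member of $\mathcal G$ with at most $n$ vertices.

**Theorem 1.** *For every proper minor-closed class $\mathcal G$ and every $H\in\mathcal G$, there are an integer $k\ge0$ and a real $c>0$ such that*
$$f_{\mathcal G}(n,H)=cn^k+O\!\left(n^k\,\frac{\log\log n}{\log n}\right).$$
*The same holds for induced copies. For planar graphs, there is an algorithm that, given $H$ and a rational $\delta>0$, computes $k$ and approximates $c$ within $\delta$.*

Write $c(H)$ for the constant for ordinary copies in planar graphs. It can be approximated, but there is no general procedure for determining it exactly.

**Theorem 2.** *No algorithm decides, given a 3-connected planar graph $H$ and a rational $q$, whether $c(H)=q$. Deciding whether $c(H)<q$ is equivalent to the halting problem.*

A real number is *polynomial-time computable* if it can be approximated within $2^{-j}$ in time polynomial in $j$. Examples are $\pi$, $e$ and all real algebraic numbers.

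**Theorem 3.** *For every polynomial-time computable real $\xi$, there are a 3-connected planar graph $H$ and rationals $p$ and $q>0$ such that*
$$f(n,H)=(p+q\xi+o(1))\,n .$$

Take $\xi=\pi$. For the resulting $H$, the function $f(n,H)$ is not eventually a quasi-polynomial. Its leading constant is also not the maximum of a rational polynomial over a simplex, because such maxima are algebraic. So optimizing the part sizes in a fixed blow-up construction does not always give the answer.

### Methods and related work

Section 2 proves Theorem 1 by sampling and duplicating small pieces of an extremal graph. Duplication is the lower-bound construction of [13, 17]. The analogous existence theorem for host graphs with a given number of edges was recently proved in [15].

For Theorems 2 and 3, we encode a tiling problem in a single graph $H$. Section 3 reduces to sets with forbidden differences, and Section 4 reduces these to tilings. Undecidability and transcendence are known for hypergraph Turán densities of finite forbidden families (see [16]). Our problem has no forbidden family with which to impose rules, so the rules must be enforced by the copies of $H$ themselves.

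Section 5 uses a hierarchical tiling in the style of Robinson [23]. Such hierarchies were used in [1, 24] to write computations into the digits of a ground state energy density. We need a version that tolerates holes and dislocations, and we construct one directly.

## 2. Existence of the constant

Fix $\mathcal G$ and $H$. Put $h=|V(H)|$, $f(n)=f_{\mathcal G}(n,H)$ and $\epsilon(n)=\log\log n/\log n$. Implicit constants depend on $\mathcal G$ and $H$. The argument applies verbatim to induced copies.

We use three known results.

* The class $\mathcal G$ is defined by finitely many excluded minors [22]. Let each have at most $t$ vertices. Then $K_t,K_{t,t}\notin\mathcal G$.
* There is $d$ such that all members of $\mathcal G$ are $d$-degenerate [21].
* There is $\gamma$ such that, for every $m\ge2$, the vertex set of each member of $\mathcal G$ has a partition into $m$ parts, the deletion of any one of which leaves treewidth at most $\gamma m$ [7]. For planar graphs this is Baker's layering [3], with $\gamma=3$.

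For a graph $W$ and $X\subseteq V(W)$, the *pieces* of $(W,X)$ are the components of $W-X$. Form $W^{(m)}$ by replacing each piece with $m$ copies, all attached to $X$ in the same way. Call $(W,X)$ a *template* if $W^{(m)}\in\mathcal G$ for all $m$.

Let $k$ be the maximum number of pieces in a template of the form $(H,S)$. Then $f(n)=\Omega(n^k)$. In any template $(W,X)$, a copy $H'$ of $H$ meets at most $k$ pieces, since $(H',V(H')\cap X)$ is itself a template.

**Lemma 2.1.** *If $G\in\mathcal G$ and $X\subseteq V(G)$, then one can obtain a template from $(G,X)$ by deleting $O(|X|+1)$ pieces.*

*Proof.* The pieces have only $O(|X|+1)$ distinct neighbourhoods, by the following standard argument. Go through the pieces in turn. Whenever a piece has two nonadjacent neighbours, use it to add an edge between them. The final graph on $X$ is a minor of $G$, so at most $d|X|$ pieces are used. The neighbourhood of every other piece is one of the at most $2^d|X|+1$ cliques of this graph.

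A neighbourhood of size at least $t$ belongs to fewer than $t$ pieces, since $G$ has no $K_{t,t}$ minor. Delete all such pieces.

Now let $C$ be a piece with neighbourhood $S$, where $|S|<t$. Consider the graphs obtainable from $G[C\cup S]$ by deletions and contractions that keep the vertices of $S$ present and distinct. The *type* of $C$ consists of $S$ and the set of those graphs with at most $t$ vertices outside $S$, up to isomorphisms fixing $S$ pointwise. (This is a version of the folio of Robertson and Seymour.) There are $O(|X|+1)$ types. Delete every piece whose type occurs fewer than $t^2$ times, and call the result $W$.

Suppose that $W^{(m)}$ has an excluded minor $J$, represented by disjoint branch trees. Delete the unused vertices outside $X$. Contract edges of the branch trees for as long as this does not identify two vertices of $X$. Every remaining vertex outside $X$ is now a whole branch set, so there are at most $t$ of them.

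The resulting graph still has a $J$ minor. It is the union of $W[X]$ and, for each piece of $W^{(m)}$, one graph from its type. At most $t$ of these graphs have a vertex outside $X$. For each $S$, at most $\binom t2$ others are needed to supply the edges inside $S$. Thus at most $t^2$ pieces of each type suffice, and $J$ is a minor of $W$. This is a contradiction. ∎

**Lemma 2.2.** *For large $n$ there is a template $(W,X)$ with $|V(W)|\le n$ and $|X|\le n^{1/2}$, whose pieces have at most $2n^{3/4}$ vertices, and which contains $(1-O(\epsilon(n)))f(n)$ copies of $H$.*

*Proof.* Let $G$ attain $f(n)$, and define a probability measure on $V(G)$ by
$$\nu(v)=\frac1{2|V(G)|}+\frac{\#\{\text{copies of }H\text{ containing }v\}}{2hf(n)} .$$
A set $Z$ has at most $2n\nu(Z)$ vertices and meets at most $2h\nu(Z)f(n)$ copies.

Put $m=\lfloor \log n/(10\log\log n)\rfloor$. Delete a set of measure at most $1/m$ to leave a graph $G'$ of treewidth $O(m)$. For any $\delta>0$, deleting $O(m/\delta)$ suitable vertices from $G'$ leaves components of measure at most $\delta$. To see this, root a tree decomposition and repeatedly cut off a lowest subtree of remaining measure greater than $\delta$, deleting its top bag.

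Let $\delta_i=n^{-1/4}m^{-2i}$. Taking unions of these separators gives sets $X_0\subseteq\dots\subseteq X_m$ such that $|X_i|=O(m/\delta_i)$ and all components of $G'-X_i$ have measure at most $\delta_i$. Choose $i<m$ with $\nu(X_{i+1}\setminus X_i)\le1/m$. Delete $X_{i+1}\setminus X_i$ and put $X=X_i$. Since $m^{2m}\le n^{1/5}$, we have $|X|\le n^{1/2}$.

Each piece now has measure at most $\delta_{i+1}\le n^{-1/4}$. Lemma 2.1 gives a template after a further deletion of measure $O(m\delta_{i+1}/\delta_i)=O(1/m)$. The total deleted measure is $O(1/m)=O(\epsilon(n))$. ∎

*Proof of Theorem 1.* Take the template from Lemma 2.2, and let $w_j$ count its copies of $H$ that meet exactly $j$ pieces. Let $n^{9/10}\le N\le n$. Keep $X$, and keep each piece independently with probability $\lambda=(1-n^{-1/20})N/n$.

Condition on the survival of a given copy. For large $n$, the number of kept vertices then has mean at most
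$$\lambda n+n^{1/2}+2kn^{3/4}\le N-\tfrac12n^{-1/20}N$$
and variance at most $2n^{3/4}N$. By Chebyshev's inequality, it exceeds $N$ with probability $O(n^{-1/20})$. Counting surviving copies only in outcomes with at most $N$ vertices gives
$$f(N)\ge(1-O(n^{-1/20}))\sum_{j=0}^k\lambda^jw_j. \tag{1}$$

Put $a(n)=f(n)/n^k$. By (1), we have $a(n)\le(1+O(\epsilon(n)))a(N)$ whenever $n^{9/10}\le N\le n$. For arbitrary $n\ge N$ with $N$ large, apply this along the sequence $n_0=N$, $n_{i+1}=\min(n,\lfloor n_i^{10/9}\rfloor)$, stopping at $n$. The numbers $\log n_i$ grow geometrically until the last step, so the errors sum to $O(\epsilon(N))$. Hence
$$a(n)\le(1+O(\epsilon(N)))\,a(N)\qquad(n\ge N). \tag{2}$$
In particular, $a$ is bounded and converges to some $c>0$, and $c\le a(N)+O(\epsilon(N))$.

Now use (1) with $N=\lceil n^{9/10}\rceil$. Since $f(N)=O(N^k)$, it gives $\sum_{j<k}w_j=O(n^{k-1/10})$. Therefore $w_k\ge f(n)-O(\epsilon(n)n^k)$. The graph $W^{(m)}$ has at most $mn$ vertices and at least $m^kw_k$ copies of $H$. Letting $m\to\infty$, we obtain
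$$c\ge w_k/n^k\ge a(n)-O(\epsilon(n)).$$
This proves the asymptotic formula.

For planar graphs we may take $t=6$, $d=5$ and $\gamma=3$. All constants and thresholds above are then computable from $h$; an explicit bound on $a$ follows from (2) and $f(N)\le N^h$. The proof of Lemma 2.1 shows that $(H,S)$ is a template exactly when $H^{(36)}$ is planar, so $k$ is computable. To approximate $c$, compute $f(n)$ by exhaustive search for a sufficiently large $n$. ∎

## 3. Planar graphs and forbidden differences

For $z\in\mathbb Z^2$, let $|z|$ be the maximum norm, and let $e_1,e_2$ be the standard basis. Overlapping copies of our graph $H$ will form spaces that resemble $\mathbb Z^2$ only locally, so we first define such spaces.

For an integer $R\ge1$, an *$R$-grid* is a finite set $X$ with a partially defined operation $x+z\in X$, for $x\in X$ and $|z|\le R$. We require $x+0=x$. Whenever $x+z$ and $x+z'$ are both defined, we also require:

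* $x+z\ne x+z'$ if $z\ne z'$;
* $(x+z)+(z'-z)$ is defined and equals $x+z'$ if $|z'-z|\le R$.

Taking $z'=0$ shows that each map $x\mapsto x+z$ is injective. A point $x$ is *interior* if $x+z$ is defined for all $|z|\le R$.

Let $D=-D$ be a set of nonzero vectors of norm at most $R$. A *$D$-packing* in $X$ is a set $A$ of interior points such that $a+d\notin A$ for all $a\in A$ and $d\in D$. Define
$$\alpha(D)=\limsup_{m\to\infty}\ m^{-2}\max\{|A|:A\subseteq\{1,\dots,m\}^2,\ (A-A)\cap D=\emptyset\}.$$
Let $\beta(D,R)$ be the supremum of $|A|/|X|$ over all $D$-packings in nonempty $R$-grids. Clearly $\alpha(D)>0$.

**Proposition 3.1.** *From $D$ and $R$ one can compute a 3-connected planar graph $H$ and a positive integer $\Delta$ such that $f(n,H)=\Theta(n)$ and*
$$\alpha(D)\le \Delta\,c(H)\le\beta(D,R).$$

### The construction

Write $D=\{d_1,\dots,d_s\}$ and put $P=100(s+1)$. Name each unit square of $\mathbb Z^2$ by its lower left corner. Its *rising* diagonal has direction $(1,1)$, and its *falling* diagonal has direction $(1,-1)$.

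Form an infinite plane graph $L$, periodic under $P\mathbb Z^2$, by adding diagonals to the square grid as follows.

* Squares congruent to $(-1,0)$, $(0,-1)$ or $(1,-1)$ get the falling diagonal.
* Squares congruent to $(10i,0)$, for $1\le i\le s$, get no diagonal. These are the *slots*.
* All other squares get the rising diagonal.

A *completion* of $L$ adds at most one diagonal to each slot. The following facts are immediate by inspection.

**(L1)** Every vertex of $L$ is incident with a diagonal.

**(L2)** In a completion, every edge lies in at most two triangles.

**(L3)** In a completion, the vertices of degree 8 are exactly the points of $P\mathbb Z^2$. The neighbours of each such point induce an 8-cycle. Their degrees, counterclockwise from the east, are $6,6,5,7,5,6,5,6$. No nontrivial symmetry of the cycle preserves this sequence.

Put $\|(x,y)\|=\max(|x|,|y|,|x-y|)$ and $N=(4R+20)P+P/2$. Let $H$ be the subgraph of $L$ induced on the hexagon $\|u\|\le N$, with two further edges for each $i$:

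* the rising diagonal of the slot $(10i,0)$;
* the falling diagonal of the slot $(10i,0)+Pd_i$.

Put $\Delta=P^2|\mathrm{Aut}(H)|$. We count *embeddings* of $H$, meaning injective homomorphisms. Each copy corresponds to $|\mathrm{Aut}(H)|$ embeddings.

If $u$ is a corner of a slot or of a square with a falling diagonal, then $\|u\|$ is within $P/10$ of a multiple of $P$. So the outer 30 layers of $H$ are those of the ordinary triangular lattice. In particular, $\Gamma_j=\{u:\|u\|=j\}$ is a cycle for $N-10\le j\le N$.

### The lower bound

Let $A\subseteq\{1,\dots,m\}^2$ have no difference in $D$, and take the union of the translates $H+Pa$ for $a\in A$. The slot $(10i,0)+Pp$ receives its rising diagonal only if $p\in A$, and its falling diagonal only if $p-d_i\in A$. It never receives both, so the union is planar. It has at most $P^2m^2+O(m)$ vertices and admits at least $|A|$ embeddings of $H$.

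### The upper bound

Let $G$ be any $n$-vertex plane graph. We show that there are at most $\beta(D,R)n/P^2$ embeddings of $H$ in $G$.

**Step 1: grouping the embeddings.** Call a set $B$ of at least five vertices *inseparable* if, for every vertex set $Z$ with $|Z|\le4$, the set $B\setminus Z$ lies in one component after $Z$ is deleted. A *block* is a maximal inseparable set.

The set $\{u:\|u\|\le N-7\}$ is inseparable in $H$. Indeed, each such $u$ has a diagonal neighbour $u+(\sigma,\tau)$ by (L1). The four axis-parallel rays from $u$, together with the ray
$$u,\quad u+(\sigma,\tau),\quad u+(2\sigma,\tau),\quad\dots,$$
meet only at $u$. Each crosses all five cycles $\Gamma_{N-4},\dots,\Gamma_N$. If $|Z|\le4$, one of these cycles avoids $Z$, and every such $u\notin Z$ reaches it along a ray avoiding $Z$.

Assign each embedding to a block of $G$ containing the image of this set. We claim that every nonempty family $\mathcal B$ of blocks satisfies
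$$\sum_{B\in\mathcal B}(|B|-4)\le\Big|\bigcup\mathcal B\Big|-4. \tag{3}$$
This is trivial for one block. Given two distinct blocks $B,B'$, maximality gives a set $Z$ of size at most four such that $B\setminus Z$ and $B'\setminus Z$ lie in different components of $G-Z$. Split $\mathcal B$ according to whether a block meets the first of these components. The unions of the two subfamilies intersect only within $Z$, so (3) follows by induction.

Fix a block $B$ with a nonempty set $\Phi$ of assigned embeddings. By (3), it suffices to prove
$$|\Phi|\le\beta(D,R)\,(|B|-4)/P^2. \tag{4}$$

**Step 2: the local structure of $G[B]$.** Let $\varphi\in\Phi$. The images of the two diagonals of a slot cannot both be edges of $G$, because contracting the twelve surrounding vertices would give a $K_5$ minor. Let $L_\varphi$ be the completion that uses exactly those slot diagonals whose images are edges.

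Call $u$ *inner* if $\|u\|\le N-9$. For inner $u$, we claim that
$$N_{G[B]}(\varphi(u))=\varphi(N_{L_\varphi}(u)). \tag{5}$$
The faces of $L$ at $u$ form a subdivided wheel $W$, and $\varphi(V(W))\subseteq B$. A subdivided wheel has a unique embedding in the sphere, so each face of $\varphi(W)$ at its hub has at most four vertices. A vertex of $B$ inside such a face would be separated by its boundary from the rest of $\varphi(W)$. Hence every neighbour of $\varphi(u)$ in $B$ lies on $\varphi(W)$, which proves (5).

Together, (5) and (L2) give a propagation rule.

**(T)** Let $\varphi,\psi\in\Phi$ and $v\in P\mathbb Z^2$. Let $abc$ and $abd$ be distinct triangles of $L$ whose vertices, and their translates by $v$, are inner. If $\varphi(w)=\psi(w+v)$ for $w=a,b,c$, then the same holds for $w=d$.

Indeed, $\varphi(d)$ is the only common neighbour of $\varphi(a)$ and $\varphi(b)$ in $B$ other than $\varphi(c)$.

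**Step 3: overlapping embeddings are aligned.** Call $u$ *central* if $|u|\le(2R+3)P$. We prove the following.

**(A)** Suppose that $\varphi,\psi\in\Phi$ and $\varphi(u)=\psi(u')$, with $u,u'$ central. Then $v=u'-u$ lies in $P\mathbb Z^2$, and $\varphi(w)=\psi(w+v)$ whenever $w$ and $w+v$ are central.

By the choice of $N$, all vertices used in this step are inner. By (5), the map $g=\psi^{-1}\varphi$ is an isomorphism from the ball of radius $2P$ about $u$ in $L_\varphi$ to the corresponding ball about $u'$ in $L_\psi$. It also preserves degrees in these completions.

Choose $o\in P\mathbb Z^2$ with $|o-u|\le P/2$. By (L3), $g$ acts on $o$ and its neighbours as a translation by some $v\in P\mathbb Z^2$. The triangles of $L$ in the box $|w-o|\le P/2+1$ cover its vertices and are connected through shared edges, since the slots are isolated squares away from its border. So (T) gives $\varphi(w)=\psi(w+v)$ throughout this box.

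In particular, $u'=u+v$, and the identity holds at the four grid neighbours of $u$. Repeating the argument along grid paths in the rectangle where $w$ and $w+v$ are both central proves (A).

**Step 4: an embedding in $\Phi$ is determined by the image of $0$.** Suppose that $\varphi(0)=\psi(0)$. By (A) and (T), the two embeddings agree on all inner vertices. Assume that they agree on $V=\{u:\|u\|\le j\}$, where $N-9\le j<N$, and identify $V$ with its image. We show that they agree on $\Gamma_{j+1}$.

First let $d\in\Gamma_{j+1}$ not be one of the six corners. It is adjacent to both ends of an edge $ab$ of $\Gamma_j$. Let $c\in\Gamma_{j-1}$ be the other common neighbour of $a$ and $b$. The set $I=V\setminus\{a,b,c\}$ is connected and contains a neighbour of $c$. There are two paths from $d$ to $I$ that meet only at $d$: follow $\Gamma_{j+1}$ in either direction and then step inward.

If $\varphi(d)\ne\psi(d)$, each of $c,\varphi(d),\psi(d)$ therefore has a path to $I$ avoiding $a$, $b$ and the other two of these vertices. But among three triangles on a common edge of a plane graph, one separates the third vertices of the other two. This contradiction shows that $\varphi(d)=\psi(d)$.

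Now let $d$ be a corner of $\Gamma_{j+1}$. The embeddings agree on its two neighbours in $\Gamma_{j+1}$ and on its neighbour $d_0\in\Gamma_j$. All three have a neighbour in the connected set $V\setminus\{d_0\}$. If $\varphi(d)\ne\psi(d)$, contracting that set gives a $K_{3,3}$ minor. So the embeddings agree at $d$ too, and by induction $\varphi=\psi$.

**Step 5: extracting an $R$-grid.** Put
$$X_j=\{\varphi(Pp):\varphi\in\Phi,\ |p|\le j\},\qquad X=X_R,\qquad A=X_0.$$
For $x=\varphi(Pp)$ and $|p|,|z|\le R$, define $x+z=\varphi(P(p+z))$ whenever this vertex lies in $X$. By (A), this is independent of the representation of $x$ and makes $X$ an $R$-grid. The points of $A$ are interior, and $|A|=|\Phi|$ by Step 4.

If $\psi(0)=\varphi(Pd_i)$, then (A) shows that both diagonals of the slot $(10i,0)+Pd_i$ are mapped by $\varphi$ to edges. Step 2 excludes this, so $A$ is a $D$-packing.

Give $\varphi(Pp)\in X_{R+1}$ the *cell* $\varphi(Pp+\{0,\dots,P-1\}^2)\subseteq B$. By (A), cells are well defined, and distinct points have disjoint cells.

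We have $X_{R+1}\ne X$. Otherwise, by (A), the union of the cells, with the images of the horizontal and vertical edges, would be a 4-regular triangle-free subgraph of $G$. This contradicts Euler's formula. Hence $|B|\ge P^2(|X|+1)\ge P^2|X|+4$, and (4) follows from $|A|\le\beta(D,R)|X|$.

The two bounds and Theorem 1 now give $k=1$ and the stated inequalities. Finally, $H$ is 3-connected: a minimal separator $S$ with $|S|\le2$ would give a planar template $(H,S)$ with at least two pieces. This proves Proposition 3.1. ∎

## 4. Forbidden differences and tilings

A *tile system* consists of a finite nonempty set $T$, a reward function $r:T\to\mathbb Z_{\ge0}$, and a relation $E_z\subseteq T^2$ for each of the eight vectors with $|z|=1$. We require $E_{-z}$ to be the transpose of $E_z$.

A *patch* is a 1-grid $Y$ with a map $\tau:Y\to T$ such that $(\tau(y),\tau(y+z))\in E_z$ whenever $|z|=1$ and $y+z$ is defined. A tiling of a square is one example. Write $\partial Y$ for the set of non-interior points, and put $r(Y)=\sum_y r(\tau(y))$.

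A *chart of radius $\rho$* at $y$ is a map $\chi:\{p:|p|\le\rho\}\to Y$ with $\chi(0)=y$ and $\chi(p')=\chi(p)+(p'-p)$ whenever $|p'-p|=1$. It need not be injective. It pulls $\tau$ back to a tiling of a square.

**Lemma 4.1.** *At most $(2\rho+1)^2|\partial Y|$ points of a patch have no chart of radius $\rho$.*

*Proof.* Call two lattice points adjacent if their difference has norm one. A chart whose image avoids $\partial Y$ extends by one layer: for a new point $q$, set $\chi(q)=\chi(p)+(q-p)$, where $p$ is an adjacent old point. The possible choices of $p$ form a connected set, so the grid axiom makes the value independent of the choice. Two adjacent new points have a common old neighbour, so the same axiom gives the required relation between them.

Thus, if $y$ has no chart of radius $\rho$, some smaller chart at $y$ has $\chi(p)\in\partial Y$. The pair $(p,\chi(p))$ determines $y$, because steps are reversible. ∎

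**Proposition 4.2.** *From a tile system and an integer $C\ge1$, one can compute $D$, $R$ and a positive integer $M$ with the following properties.*

*(a) If there are tilings of arbitrarily large squares whose mean rewards tend to $\theta$, then $\alpha(D)\ge(C+\theta)/M^2$.*

*(b) For every $D$-packing $A$ in an $R$-grid $X$, there are a patch $Y$ and a real $u\ge|\partial Y|/8$ such that*
$$|X|=M^2(|Y|+u),\qquad |A|\le C|Y|+r(Y)+20u .$$

*Proof.* Choose disjoint sets $S_t$ of powers of 10, with $|S_t|=C+r(t)$ for $t\in T$. Let $S$ be their union, and put
$$\mu=\max S,\qquad M=100\mu+1,\qquad R=10M.$$
Identify an integer $s$ with $(s,0)$. A signed sum of at most nine members of $S$ vanishes only if the coefficient of each member is zero. We call this *formal cancellation*.

Call a vector *allowed* if it has the form $Mz+s'-s$, with $s\in S_t$ and $s'\in S_{t'}$, where $t=t'$ if $z=0$ and $(t,t')\in E_z$ if $|z|=1$. There is no condition if $|z|\ge2$. Let $D$ be the set of vectors of norm at most $3M$ that are not allowed.

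For a tiling $\tau$ of a square, all differences in $\{Mp+s:s\in S_{\tau(p)}\}$ are allowed. This proves (a). We prove (b) in three steps. All vectors that occur have norm at most $R$, so the grid axioms justify adding and cancelling them.

*Clusters.* An allowed vector has norm at most $\mu$ or at least $M-\mu$. So the relation "$a'=a+z$ with $|z|\le\mu$" is an equivalence relation on $A$. Call its classes *clusters*, and call a cluster *large* if it has at least six points.

Fix a point $a$ of a large cluster. Its other points have the form $a+s_i'-s_i$, where $s_i\ne s_i'$ lie in a common $S_t$. Any two of these points differ by an element of $S-S$. Formal cancellation gives $s_i=s_j$ or $s_i'=s_j'$ for all $i,j$. Pairwise intersecting edges of a bipartite graph form a star, so either all the $s_i$ are equal or all the $s_i'$ are equal.

Consequently, the cluster has the form
$$y+\varepsilon F,\qquad y\in X,\quad\varepsilon\in\{1,-1\},\quad F\subseteq S_t .$$
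Fix such a representation. Call $y$, $\varepsilon$ and $t$ its *base*, *sign* and *tile*.

*Alignment.* Let $y+\varepsilon F$ and $y'+\varepsilon'F'$ be distinct large clusters with tiles $t,t'$. Suppose that $y'=y+w$ with $|w|\le2M$. We claim that
$$\varepsilon=\varepsilon',\qquad w=\varepsilon Mz\ \text{ for some }z\ne0,\qquad (t,t')\in E_z\ \text{ if }|z|=1. \tag{6}$$

All vectors $\varepsilon w+\varepsilon\varepsilon's'-s$, for $s\in F$ and $s'\in F'$, are allowed. They lie within $4\mu$ of each other, so they belong to a single set $Mz+(S-S)$. Here $z\ne0$, since the clusters are distinct. Put $g=\varepsilon w-Mz$.

One pair $(s,s')$ expresses $g$ as a signed sum of four members of $S$. Since both clusters are large, we can then choose distinct $s\in F$ and $s'\in F'$ outside these four. Write
$$g+\varepsilon\varepsilon's'-s=b'-b,\qquad b,b'\in S,$$
where $b,b'$ witness that the corresponding vector is allowed. Formal cancellation forces $b=s$, $b'=s'$, $\varepsilon\varepsilon'=1$ and $g=0$. This proves (6).

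In particular, distinct large clusters have distinct bases. Let $Y$ be the set of bases. For $|z|\le1$, define the $z$-neighbour of a base $y$ of sign $\varepsilon$ to be $y+\varepsilon Mz$, if this lies in $Y$. By (6), $Y$ is a patch.

*Counting.* Let $Q=\{z:|z|\le50\mu\}$, so that $|Q|=M^2$. By (6), the sets $y+Q$ for $y\in Y$ are disjoint. Let $U$ be the complement of their union in $X$, and put $u=|U|/M^2$. Then $|X|=M^2(|Y|+u)$.

If $y\in\partial Y$, then $y+Mz\notin Y$ for some $|z|=1$. It follows that $y+Mz+Q\subseteq U$, since (6) shows that this set could meet $y'+Q$ only if $y'=y+Mz$. For fixed $z$, these sets are disjoint as $y$ varies. Hence $|\partial Y|\le8u$.

Choose a point $a$ in each cluster that is not large. The sets $a+\{z:|z|\le25\mu\}$ are disjoint and lie in $U$, because points in distinct clusters cannot differ by a vector of norm less than $M-\mu$. Each set has at least $M^2/4$ points. So there are at most $4u$ such clusters, containing at most $20u$ points of $A$. The large clusters contain at most $C|Y|+r(Y)$ points. ∎

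*Proof of Theorem 2.* By Berger's theorem [4], deciding whether a finite set of Wang tiles fails to tile the plane is equivalent to the halting problem. Regard such a set as a tile system with zero rewards and no diagonal constraints. Apply Proposition 4.2 with $C=21$, and then Proposition 3.1. Put $q=21/(\Delta M^2)$.

Every packing satisfies
$$\frac{|A|}{|X|}\le\frac1{M^2}\left(21-\frac{u}{|Y|+u}\right). \tag{7}$$
If the tiles tile the plane, then $\alpha(D)\ge21/M^2\ge\beta(D,R)$, so $c(H)=q$.

Otherwise, by compactness, they fail to tile a square of some radius $\rho$. No patch then has a chart of radius $\rho$. Lemma 4.1 gives $|Y|\le8(2\rho+1)^2u$, and (7) gives $\beta(D,R)<21/M^2$. Hence $c(H)<q$.

This reduces the halting problem to both questions. Conversely, the algorithm of Theorem 1 eventually certifies every true inequality $c(H)<q$. ∎

## 5. Prescribing the constant

**Proposition 5.1.** *Let $b_0,b_1,\dots$ be a bounded sequence of nonnegative integers, with $b_j$ computable in time polynomial in $j$. Put $\theta=\sum_{j\ge0}b_j4096^{-j-1}$. There are a tile system that tiles arbitrarily large squares and an integer $K$ such that every patch satisfies*
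$$\big|r(Y)-\theta|Y|\big|\le K|\partial Y|. \tag{8}$$

The system will have nodes on levels $j=0,1,\dots$, with level $j$ having density $4^{-j-1}$. Each node on level $j$ produces $b_j$ coins, and 1024 coins can be exchanged for one coin on the level below. A boundary point disturbs only $O(256^j)$ nodes on level $j$, so its total effect is bounded.

A tile is a finite list of labels. We use one standard device repeatedly: a relation between a cell and the nearest cell of a specified kind to its left, or below it, can be imposed by nearest-neighbour rules. The intervening cells simply carry a copy of the relevant labels.

### The hierarchy

Let $v_2$ denote the 2-adic valuation, with $v_2(0)=\infty$. Column $x$ has *level* $v_2(x)$, and row $y$ has level $v_2(y)$. In the *standard pattern*, a cell $(x,y)\ne(0,0)$ has the *mark* $v_2(x)-v_2(y)$, truncated to $[-2,2]$.

Cells of mark 0 are *nodes*. The nodes of level $j$ are the points $2^j(2a+1,2b+1)$, and such a node has *phase* $(a,b)\bmod2$.

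We give each tile a mark and each node a phase $\pi\in\{0,1\}^2$, subject to these rules.

**(S1)** Cells store coordinates modulo 2, which advance correctly between neighbours. Rows and columns with odd stored coordinate are *basic*.

**(S2)** In a basic row, the marks are alternately zero and positive. In any other row, after omitting the marks $-2$, they follow the repeating pattern $-1,0,-1,+$, where $+$ is 1 or 2. Columns obey the same rules with all marks negated.

**(S3)** Moving to the next node in a row adds $e_1$ to the phase modulo 2. Moving to the next node in a column adds $e_2$. A positive mark equals $1+\pi_1$, where $\pi$ is the phase of the nearest node to its left. A negative mark equals $-1-\pi_2$, where $\pi$ is the phase of the nearest node below it.

The standard pattern on the positive quadrant obeys these rules.

**Lemma 5.2.** *Consider a tiling of a square obeying (S1)–(S3), and let $j\ge0$. After a translation of coordinates, all marks and phases on rows and columns of level at most $j$ are standard, except within distance $O(2^j)$ of the border.*

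*Proof.* First translate so that the basic lines are the odd ones. Assume that the lines of level below $j$ are standard, and consider a row of level $j$.

Its marks at multiples of $2^j$ are alternately zero and positive. For $j=0$ this is (S2). For $j\ge1$, the row has mark $-1$ at columns of level $j-1$, and mark $-2$ at columns of lower level. Between consecutive columns of level $j-1$ there is just one remaining cell, at a multiple of $2^j$, so the assertion again follows from (S2).

Similarly, a column of level $j$ has alternately zero and negative marks at multiples of $2^j$. Where such a row and column cross, the mark must be zero. By alternation, these crossings are exactly the nodes on those lines.

By (S3), their phases are standard up to a common additive constant. A translation in $2^{j+1}\mathbb Z^2$ removes that constant and preserves the lower levels. Then (S3) makes the remaining marks on level $j$ standard.

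This step inspects only cells within distance $O(2^j)$. Summing these distances over the levels proves the lemma. ∎

We may now add labels to nodes and impose relations between consecutive nodes in a row or column. We may also impose relations between a node $p$ of level $j+1$ and its *child* $p-(2^j,2^j)$. The child is reached by going left to the nearest mark $-1$, and then down to the nearest node. The children are exactly the nodes of phase $(0,0)$.

### Computing the digits

Fix a deterministic one-tape Turing machine with the following behaviour. On a blank tape of $2^{j+1}$ cells with marked ends, it stays on the tape and halts with output $b_j$ in $O(8^j)$ steps. Such a machine finds $j$ by counting the cells and then computes $b_j$. A large enough fixed alphabet provides the required space. Choose $\ell\ge2$ so that the running time is always less than $\ell8^j$.

Give each node counters $\kappa_1\in\mathbb Z/4\mathbb Z$ and $\kappa_2\in\mathbb Z/16\mathbb Z$. Require $\kappa_1$ to be constant along columns of nodes, and $\kappa_2$ along rows of nodes.

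* On level 0, use stored coordinates modulo $32\ell$ to impose $\kappa_1=\lfloor x/4\rfloor$ and $\kappa_2=\lfloor y/(2\ell)\rfloor$.
* On higher levels, each node also stores its child's counters. From one node to the next in direction $e_i$, the counter $\kappa_i$ increases by one if the child's $\kappa_i$ changes from $-1$ to $0$. Otherwise it stays the same.

Children of consecutive nodes are two nodes apart on their own level. So, measured in nodes, the runs of constant $\kappa_1$ double in length from one level to the next, and those of $\kappa_2$ grow by a factor of eight. The counters therefore divide level $j$ into rectangles of $2^{j+1}$ by $\ell8^j$ nodes. Each rectangle has diameter $O(16^j)$ in $\mathbb Z^2$.

Require each rectangle to contain the space-time diagram of the machine, using the usual local encoding. The bottom row holds the initial configuration, each later row holds the next configuration, and a halting configuration is repeated.

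Each node $v$ also has a digit $b(v)\in\{0,\dots,b^*\}$, where $b^*=\max_jb_j$. The digit must be constant within the rectangle, and must equal the output wherever a halting state occurs. Thus $b(v)=b_j$ in every complete rectangle on level $j$.

### Exchanging coins

Each node has integer labels
$$0\le a(v)<1024,\qquad 0\le \operatorname{in}(v),\ \operatorname{out}(v)\le b^*+1 .$$
If $v$ is the child of $p$, require $\operatorname{in}(v)=\operatorname{out}(p)$. If the phase of $v$ is not $(0,0)$, require $\operatorname{in}(v)=0$. If $v'$ is the next node after $v$ in its row, require
$$a(v')+1024\operatorname{out}(v)=a(v)+b(v)+\operatorname{in}(v). \tag{9}$$
A node in a basic row has reward $\operatorname{out}(v)$. All other cells have reward zero. This completes the tile system.

The system tiles $\{1,\dots,2^J-1\}^2$ for every $J$. Use the standard pattern, and fill in the counters and computations from level 0 upward. Rectangles cut by the border receive part of a full diagram.

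Then fill in the coin labels from the top level downward, with $\operatorname{in}=0$ at the top. In each row, start with $a=0$ and solve (9) from left to right by division with remainder. The labels stay in range, since
$$\frac{1023+b^*+(b^*+1)}{1024}\le b^*+1.$$

### Proof of the estimate (8)

Let $Y$ be any patch. Let $V_j$ be the set of nodes from which the next node in direction $e_1$ is reached after exactly $2^{j+1}$ steps. Since $Y$ is finite, $V_j$ is empty for large $j$.

Wherever a chart is standard on levels at most $j+1$, the members of $V_j$ are precisely its nodes of level $j$. Indeed, nodes outside those levels have both coordinates divisible by $2^{j+2}$.

By Lemma 5.2 and the sizes of the rectangles, there is a constant $K_0$ with the following property. Within distance $2^{j+4}$ of the centre of any chart of radius $K_016^j$, all levels up to $j+2$ are standard and every node of level $j$ has digit $b_j$. Call a point *$j$-good* if it has such a chart. By Lemma 4.1, the number $\eta_j$ of other points satisfies
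$$\eta_j=O(256^j|\partial Y|). \tag{10}$$
Here and below, the implicit constants are independent of $j$ and $Y$.

Count the pairs $(y,p)$, with $y\in Y$ and $p\in\{0,\dots,2^{j+1}-1\}^2$, for which $p_1$ steps right followed by $p_2$ steps up lead from $y$ into $V_j$. A $j$-good point starts exactly one such walk. A $j$-good member of $V_j$ ends exactly $4^{j+1}$ of them. Any point starts or ends at most $4^{j+1}$. Hence
$$|V_j|=4^{-j-1}|Y|+O(\eta_j). \tag{11}$$

Put $F_j=\sum_{v\in V_j}\operatorname{out}(v)$, and sum (9) over the $j$-good members of $V_j$. On these points, $v\mapsto v'$ is an injection into $V_j$. So the terms $a(v)$ and $a(v')$ cancel up to $O(\eta_j)$.

The correspondence between children and parents consists of $2^j$ diagonal steps, so it is one-to-one. It covers every $j$-good member of $V_{j+1}$ and every $j$-good member of $V_j$ of phase $(0,0)$. Therefore the terms $\operatorname{in}(v)$ sum to $F_{j+1}+O(\eta_j)$. With (11), we obtain
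$$1024F_j=b_j4^{-j-1}|Y|+F_{j+1}+O(\eta_j).$$

Multiply by $1024^{-j-1}$ and sum over $j$. The terms $F_j$ telescope, and (10) gives
$$F_0=\theta|Y|+O\Big(\sum_{j\ge0}(256/1024)^j|\partial Y|\Big)=\theta|Y|+O(|\partial Y|).$$
Finally, $r(Y)=F_0+O(\eta_0)$. This proves Proposition 5.1. ∎

*Proof of Theorem 3.* Put $Q=4096$. In time polynomial in $j$, compute integers $m_j$ with $|m_j-Q^j\xi|\le1$. Define
$$b_j=m_{j+1}-Qm_j+Q+1\in\{0,\dots,2Q+2\}.$$
Telescoping gives
$$\theta=\sum_{j\ge0}b_jQ^{-j-1}=\xi-m_0+\frac{Q+1}{Q-1}.$$

Take the tile system and the constant $K$ from Proposition 5.1, and apply Proposition 4.2 with $C=8K+20$. By (8), tilings of large squares have mean reward tending to $\theta$. So $\alpha(D)\ge(C+\theta)/M^2$.

For every packing, (8) and $|\partial Y|\le8u$ give
$$|A|\le(C+\theta)|Y|+(8K+20)u\le(C+\theta)(|Y|+u)=\frac{C+\theta}{M^2}|X| .$$
So $\beta(D,R)\le(C+\theta)/M^2$. Proposition 3.1 now yields a 3-connected planar graph $H$ with
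$$f(n,H)\sim\frac{C+\theta}{\Delta M^2}\,n .$$
This constant has the required form $p+q\xi$. ∎

**Remark.** The proofs also show that Motzkin's density $\alpha(D)$, for finite $D\subset\mathbb Z^2$, can be transcendental, and that comparing it with a rational number is undecidable. In dimension one it is always rational, because it is attained by a periodic set [5].
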